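\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\TC}{\mathsf{TC}^0}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RF}{\textup{\textsc{RootFinding}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\title{Polynomial Root Finding and Post-selection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Finding the complex roots of a polynomial is one of the oldest algorithmic problems. Neff (FOCS, 1990) proved that it is in $\mathsf{NC}$, and Je\v{r}\'abek (Theoretical Computer Science, 2012) proved that it is in uniform $\TC$ when the degree is a constant. This paper determines its parallel complexity for arbitrary degree. Given the coefficients in binary and a precision $t$ in unary, all roots can be computed to $t$ binary places, together with their multiplicities, by uniform threshold circuits of constant depth and polynomial size. This is optimal, since the problem is $\TC$-hard. In particular, root finding needs only logarithmic space. The proof starts from the post-selected sign test with which Le Gall, Nishimura and Yakary{\i}lmaz proved $\mathsf{PostBQL}=\mathsf{PL}$. We read this test as a rational function and use it to sort the roots before any of them is known.
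\end{abstract}

\section{Introduction}\label{sec:intro}

\paragraph{Root finding in parallel.}
Root-finding algorithms typically improve an approximation step by step, or split the polynomial into two factors and recurse. How much of this sequential structure is necessary has been studied since the 1980s. Ben-Or, Feig, Kozen and Tiwari~\cite{BFKT88} gave an $\mathsf{NC}$ algorithm for polynomials whose roots are all real. Neff~\cite{Nef94} treated all integer polynomials, in parallel time $O(\log^3 N)$, where $N$ is the sum of the degree, the coefficient length and the precision. Later algorithms~\cite{NR96,Pan96} greatly reduced the total work. In terms of complexity classes, Allender~\cite{All04} lists root finding as lying in the $\#\mathsf{L}$ hierarchy and as not known to lie in $\mathsf{GapL}$ (see the discussion in~\cite{Jer12}).

Je\v{r}\'abek~\cite{Jer12} showed that polynomials of \emph{constant} degree can be solved in uniform $\TC$, the class of constant-depth polynomial-size threshold circuits. For degree $n$ his circuits have depth $O(n)$ and size $N^{O(n)}$. To our knowledge, it has remained open whether root finding in arbitrary degree is in $\TC$, in $\mathsf{NC}^1$, or even in logarithmic space.

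\paragraph{Constant-depth computation with roots.}
Andrews and Wigderson~\cite{AW24} showed that many \emph{symmetric} functions of the roots can be computed from the coefficients by constant-depth arithmetic circuits. They deduced constant-depth algorithms for the resultant and the greatest common divisor. Andrews, Garg and Schost~\cite{AGS26} gave uniform Boolean versions and placed Hilbert's Nullstellensatz in the counting hierarchy $\mathsf{CH}$, the exponential-size analogue of $\TC$. Recent preprints of Meiburg~\cite{Mei26} and of OpenAI~\cite{OAI26} place the existential theory of the reals in $\mathsf{CH}$, and the latter also covers existential--universal sentences. Root finding presents a further difficulty. An individual root is not a symmetric function of the roots. Moreover, a test that counts the roots in a region gives digits only by a search, and a constant number of rounds of that search yields only $O(\log N)$ digits.

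\paragraph{Post-selection.}
Aaronson~\cite{Aar05} proved $\mathsf{PostBQP}=\mathsf{PP}$, and Le Gall, Nishimura and Yakary{\i}lmaz~\cite{LNY21} proved the space-bounded analogue $\mathsf{PostBQL}=\mathsf{PL}$. The proof in~\cite{LNY21} first encodes the bias of a probabilistic machine in an amplitude $z$. It must then find the sign of $z$, although $z$ may be exponentially small and its order of magnitude is unknown. The solution~\cite[Section~3.3]{LNY21} is to run one test for \emph{every} order of magnitude and to keep only the runs in which all the tests agree. A test at the wrong scale does no harm, and a test at the right scale tilts the outcome. No test depends on the result of another, and we use this to remove the search from root finding.

\paragraph{Our results.}
In the problem $\RF$, the input is a polynomial with Gaussian rational coefficients and a precision $t$ in unary. The output is the list of its distinct complex roots, truncated to $t$ binary places, and their multiplicities (see Section~\ref{sec:problem} for the definition). Nothing is assumed about the degree or about the position of the roots.

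\begin{mainthm}
$\RF$ is computable in $\mathsf{DLOGTIME}$-uniform $\TC$, and it is $\TC$-hard.
\end{mainthm}

Solving a polynomial equation of arbitrary degree therefore has the same parallel complexity as multiplying two integers. In particular, $\RF$ is in $\mathsf{NC}^1$ and in deterministic logarithmic space. The size of our circuits is a polynomial of large degree, and we make no claim about sequential efficiency. Section~\ref{sec:related} gives consequences for root location, for eigenvalues, and for polynomials given by straight-line programs.

\paragraph{Overview of our techniques.}
Let $\lambda_1,\dots,\lambda_n$ be the roots. The proof has three parts.

First, we run the test of~\cite{LNY21} on a complex amplitude $z$, and we keep the two surviving amplitudes instead of their squared moduli. This gives a rational function $S(z)$ of polynomial degree. It is exponentially close to $\sgn\re z$ over exponentially wide ranges of $|z|$, provided that the \emph{angle} between $z$ and the imaginary axis is at least inverse polynomial (Section~\ref{sec:test}).

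Second, we apply the test to all differences of roots. After a suitable rotation $u$, no difference is too close in angle to the imaginary axis, and the rational function
\[
R(y)=\sum_{l=1}^n S\bigl(u(y-\lambda_l)\bigr)
\]
maps each root almost exactly to a small integer, its rank. Distinct roots have distinct ranks. Let $\Lambda_r$ be the interpolation polynomial that is $1$ at the rank $r$ and $0$ at the other ranks. Then $\sum_j\lambda_j\Lambda_r(R(\lambda_j))$ is almost exactly the root of rank $r$ times its multiplicity. This expression is symmetric in the roots, so it can be computed from the coefficients (Section~\ref{sec:rank}).

Third, since a suitable $u$ is not known in advance, we try $n^2+1$ candidates in parallel and certify an answer by multiplying out (Section~\ref{sec:all}). The resulting algorithm is classical and deterministic.

Several ingredients have a long history. The function $S$ is a variant of Newman's approximation~\cite{New64}, which was brought into complexity theory by Beigel, Reingold and Spielman~\cite{BRS95}. Newman-type approximation in sectors is familiar in numerical analysis~\cite{GT19}, as is the use of the sign function to split a spectrum or a polynomial in two~\cite{Rob80,Car96}. Sorting by all pairwise comparisons goes back to Muller and Preparata~\cite{MP75}. The symmetric functions are computed by the method of~\cite{BFSS06,AW24}. The new step is to carry out the whole sort inside one symmetric rational function, which separates all the roots at once.

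\section{Preliminaries}\label{sec:prelim}

Throughout the paper $i=\sqrt{-1}$, and $\sgn 0=0$.

\subsection{Uniform threshold circuits}\label{sec:circuits}

We write $\TC$ for $\mathsf{DLOGTIME}$-uniform $\TC$~\cite{BIS90}. A function is in $\TC$ if its output length is polynomially bounded and its output bits are decided in $\TC$. These functions are closed under composition and under parallel application to a list of inputs. They include counting, sorting a list under a $\TC$ comparison, and selecting the first item of a list that passes a $\TC$ test. See~\cite[Section~2]{Jer12} for these conventions. We use the following theorem of Hesse, Allender and Barrington~\cite{HAB02}: \emph{iterated addition, iterated multiplication and division with remainder of binary integers are in $\TC$, and so is the conversion from Chinese remainder representation to binary.}

A polynomial always has a bounded number of variables and is given by the dense list of its coefficients. A polynomial over $\QQ(i)$ is stored as a polynomial over $\ZZ[i]$ and a positive integer denominator. Fractions are never reduced, and a common denominator is obtained by multiplying denominators.

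Iterated sums and iterated products of such polynomials are in $\TC$. For products, regard $i$ as one more variable, and let the variables be $x_0,\dots,x_{c-1}$. Suppose that there are $m$ integer polynomials, each of degree at most $d$ and with sum of absolute values of coefficients at most $2^\ell$. Put $W=m\ell+2$, substitute $x_j=2^{W(md+1)^j}$, and multiply the resulting integers. After adding $2^{W-1}$ to each block of $W$ bits, we can read the coefficients of the product from the blocks. Finally we use $i^2=-1$. It follows that powers with unary exponents, substitution, evaluation and interpolation are in $\TC$ as well.

\subsection{The root-finding problem}\label{sec:problem}

An instance of $\RF$ is a nonconstant polynomial $F\in\QQ(i)[x]$ and an integer $t\ge0$ in unary. Let $\alpha_1,\dots,\alpha_s$ be the distinct roots of $F$, in lexicographic order of $(\re\alpha_j,\im\alpha_j)$, and let $e_1,\dots,e_s$ be their multiplicities. The required output is the list
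\[
\bigl(\lfloor 2^t\re\alpha_j\rfloor,\ \lfloor 2^t\im\alpha_j\rfloor,\ e_j\bigr),\qquad j=1,\dots,s.
\]
This is the specification of~\cite{Jer12}, with the order of the roots made explicit.

Let $n$ be the degree of $F$. After multiplying $F$ by a constant, we may assume that $F\in\ZZ[i][x]$ and that its leading coefficient $a$ is a positive integer. Then
\[
f(x)=a^{n-1}F(x/a)
\]
is a monic polynomial over $\ZZ[i]$ whose roots are $a$ times those of $F$. We write $\lambda_1,\dots,\lambda_n$ for the roots of $f$, repeated according to multiplicity. From the bit lengths of the coefficients we obtain an integer $b\ge1$ such that all coefficients of $f$ have modulus at most $2^b-1$. Cauchy's bound gives $|\lambda_j|\le2^b$. All of this preprocessing is in $\TC$, and $b$ is polynomially bounded.

The numbers $\lambda_j$ and $\overline{\lambda_j}$ are the roots of the monic polynomial $f\bar f\in\ZZ[x]$, of degree $2n$, where $\bar f$ has the conjugate coefficients. The norm of a nonzero algebraic integer is a nonzero integer. Hence, if $\xi\neq0$ is an algebraic integer of degree at most $\Delta$ whose conjugates all have modulus at most $H$, where $H\geq 1$, then
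\begin{equation}\label{eq:liouville}
|\xi|\ge H^{-\Delta}.
\end{equation}
A difference $\lambda_j-\lambda_l$ has degree at most $4n^2$, and its conjugates have modulus at most $2^{b+1}$. So, with $B=4n^2(b+1)$,
\begin{equation}\label{eq:sep}
2^{-B}\le|\lambda_j-\lambda_l|\le2^{b+1}\qquad\text{whenever }\lambda_j\ne\lambda_l.
\end{equation}

\subsection{Sums and products over the roots}\label{sec:symmetric}

The following lemma is a Boolean form of a result of Andrews and Wigderson~\cite{AW24}; see also~\cite{BFSS06,AGS26}. We include a proof for completeness. Here $y$ denotes a bounded, possibly empty, tuple of variables.

\begin{lemma}\label{lem:sym}
Given $f$ and $g,h\in\QQ(i)[x,y]$, one can compute in $\TC$ the polynomials
\[
U(y)=\sum_{j=1}^n g(\lambda_j,y)\prod_{l\ne j}h(\lambda_l,y),
\qquad
V(y)=\prod_{j=1}^n h(\lambda_j,y).
\]
At every point where $V(y)\neq0$, we have $U(y)/V(y)=\sum_j g(\lambda_j,y)/h(\lambda_j,y)$.
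\end{lemma}

\begin{proof}
Let $\varphi(s)=s^nf(1/s)=\prod_j(1-\lambda_js)$ and $\pi_k=\sum_j\lambda_j^k$. As formal power series,
\[
\sum_{k\ge1}\pi_ks^k=-s\varphi'(s)/\varphi(s).
\]
Since $\varphi(0)=1$, we have $1/\varphi\equiv\sum_{m=0}^{K}(1-\varphi)^m \pmod{s^{K+1}}$. So $\pi_0=n,\pi_1,\dots,\pi_K$ are computable in $\TC$ when $K$ is given in unary. For any given polynomial $q(x,y)$ we can therefore compute $\sum_jq(\lambda_j,y)$, by replacing each $x^k$ with $\pi_k$.

Introduce a new variable $w$, and compute in this way, for $k=1,\dots,n$ in parallel,
\[
q_k(y,w)=\sum_j\bigl(h(\lambda_j,y)+w\,g(\lambda_j,y)\bigr)^k.
\]
Newton's identities state that
\[
\prod_j\Bigl(1+s\bigl(h(\lambda_j,y)+w\,g(\lambda_j,y)\bigr)\Bigr)
\equiv\sum_{m=0}^n\frac1{m!}\Bigl(\sum_{k=1}^n\frac{(-1)^{k-1}}{k}\,q_k(y,w)\,s^k\Bigr)^{m}
\pmod{s^{n+1}}.
\]
The right-hand side is computable in $\TC$ by Section~\ref{sec:circuits}. Its coefficient of $s^nw^0$ is $V$, and its coefficient of $s^nw^1$ is $U$.
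\end{proof}

\section{Main Result}\label{sec:main}

The hardness part of the Main Theorem is easy, and was already observed in~\cite{Jer12}.

\begin{theorem}\label{thm:hard}
$\RF$ is hard for $\TC$ under $\mathsf{AC}^0$ Turing reductions.
\end{theorem}

\begin{proof}
For positive integers $v$ and $w$, the output on $F=wx-v$ and $t=0$ contains $\lfloor v/w\rfloor$. Integer division is $\TC$-hard under these reductions (see~\cite{HAB02}).
\end{proof}

The main work is to prove the following statement. We pass from approximations to exact digits in Section~\ref{sec:exact}.

\begin{theorem}\label{thm:approx}
There is a $\TC$ function which, given a nonconstant $F\in\QQ(i)[x]$ of degree $n$ and $t$ in unary, outputs $z_1,\dots,z_n\in\QQ(i)$ such that $|z_j-\alpha'_j|<2^{-t}$ for all $j$, for some listing $\alpha'_1,\dots,\alpha'_n$ of the roots of $F$ with multiplicity.
\end{theorem}

It suffices to approximate the roots of $f$, because dividing by $a\ge1$ does not increase the error. We may also assume $t\ge B+2$. We fix the parameters
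\begin{equation}\label{eq:params}
\begin{gathered}
E=n(t+b+2),\qquad T=E+n(b+2),\qquad \tau=5n^2+b+T,\\
Q=6n^4,\qquad M=2Q(\tau+2).
\end{gathered}
\end{equation}
Like $B$, they are polynomially bounded and are available in unary. The three parts of the proof occupy the next three subsections.

\subsection{The post-selected sign test}\label{sec:test}

Let $z\in\CC$ and $p\in\ZZ$. In the basis $\{\ket+,\ket-\}$, the unnormalized qubit $2^p\ket0+z\ket1$ has amplitudes proportional to $2^p+z$ and $2^p-z$. Following~\cite[Section~3.3]{LNY21}, take such qubits for all scales $p=-B,\dots,B$, and post-select on the event that they are all $\ket+$ or all $\ket-$. With $M$ qubits for each scale, the remaining state is proportional to
\[
P(z)\,\ket{+\cdots+}+P(-z)\,\ket{-\cdots-},
\qquad\text{where}\quad
P(z)=\prod_{p=-B}^{B}(2^p+z)^M .
\]
A measurement would compare $|P(z)|^2$ with $|P(-z)|^2$. These quantities involve $\bar z$, so Lemma~\ref{lem:sym} does not apply to them. We therefore keep the amplitudes and define the rational function
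\[
S(z)=\frac{P(z)-P(-z)}{P(z)+P(-z)} .
\]
Call $z$ \emph{testable} if $z=0$, or if $2^{-B}\le|z|\le2^B$ and $|\re z|\ge|z|/Q$.

\begin{lemma}\label{lem:test}
If $z$ is testable, then $P(z)+P(-z)\ne0$ and $|S(z)-\sgn\re z|\le2^{-\tau}$.
\end{lemma}

\begin{proof}
For $z=0$ the denominator is $2P(0)>0$ and $S(0)=0$. The denominator is even and $S$ is odd, so it remains to treat $\re z>0$. In this case $P(z)\ne0$, and for every $p$
\[
\left|\frac{2^p-z}{2^p+z}\right|^2=1-\frac{4\cdot2^p\re z}{|2^p+z|^2}\le1 .
\]
There is a scale $p\in\{-B,\dots,B\}$ for which $\kappa=|z|/2^p$ lies in $[1,2)$. At this scale,
\[
\frac{4\cdot2^p\re z}{|2^p+z|^2}\ge\frac4Q\cdot\frac{\kappa}{(1+\kappa)^2}\ge\frac8{9Q}.
\]
Hence $\rho=P(-z)/P(z)$ satisfies
\[
|\rho|\le\Bigl(1-\frac8{9Q}\Bigr)^{M/2}\le e^{-\frac89(\tau+2)}\le2^{-\tau-2}.
\]
Thus $P(z)+P(-z)=P(z)(1+\rho)\neq0$, and $|S(z)-1|=2|\rho|/|1+\rho|\le4|\rho|\le2^{-\tau}$.
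\end{proof}

\subsection{Ranking the roots}\label{sec:rank}

Call $u\in\ZZ[i]\setminus\{0\}$ a \emph{good direction} if $u(\lambda_j-\lambda_l)$ is testable for all $j$ and $l$. The real part of a difference of roots can be exponentially small compared with its modulus. However, there are only polynomially many differences, and so a small set of directions always contains a good one.

\begin{lemma}\label{lem:direction}
At least one of the numbers $u_k=1+ki$, for $k=0,1,\dots,n^2$, is a good direction.
\end{lemma}

\begin{proof}
Put $K=n^2$ and $\delta=1/(3K)$. For $z=x+yi\ne0$ we have $\re(u_kz)=x-ky$. We claim that at most one $k\in\{0,\dots,K\}$ satisfies $|x-ky|<\delta|z|$. Suppose that $k<k'$ both do. Subtracting gives $|y|<2\delta|z|$. Since $k\le K-1$, we get $|x|\le|x-ky|+k|y|<(2K-1)\delta|z|$. Then $|z|\le|x|+|y|<(2K+1)\delta|z|\le|z|$, a contradiction.

Up to sign, there are at most $n(n-1)/2\le K$ nonzero differences $z=\lambda_j-\lambda_l$. So some $k$ satisfies $|\re(u_kz)|\ge\delta|z|$ for all of them. As $1\le|u_k|\le2K$, we obtain
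\[
|\re(u_kz)|\ge\frac{|u_kz|}{6K^2}=\frac{|u_kz|}{Q}.
\]
Finally, \eqref{eq:sep} gives $2^{-B}\le|u_kz|\le2n^2\cdot2^{b+1}\le2^B$.
\end{proof}

For a good direction $u$, define the \emph{rank} of $\lambda_j$ to be the integer
\[
r_j=\sum_{l=1}^n\sgn\re\bigl(u(\lambda_j-\lambda_l)\bigr)\in\{-n,\dots,n\}.
\]
Equal roots have equal ranks. Conversely, if $\lambda_j\ne\lambda_{j'}$, then $\re(u\lambda_j)\ne\re(u\lambda_{j'})$ by testability, say $\re(u\lambda_j)>\re(u\lambda_{j'})$. Every term of $r_j$ is then at least the corresponding term of $r_{j'}$, and the inequality is strict for $l=j'$. Thus
\begin{equation}\label{eq:rank}
r_j=r_{j'}\iff\lambda_j=\lambda_{j'} .
\end{equation}
Let $m_r$ be the number of indices $j$ with $r_j=r$. If $m_r>0$, then by~\eqref{eq:rank} there is a unique root $\lambda^{(r)}$ of rank $r$, and its multiplicity is $m_r$.

We now describe a computation that can be attempted for any $u$, good or not. Apply Lemma~\ref{lem:sym} to
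\[
g(x,y)=P(u(y-x))-P(u(x-y)),\qquad h(x,y)=P(u(y-x))+P(u(x-y)).
\]
Each of the polynomials $P(\pm u(y-x))$ is a product of $(2B+1)M$ linear polynomials, so $g$ and $h$ are computable in $\TC$. We obtain $U,V\in\QQ(i)[y]$ such that, wherever $V(y)\ne0$,
\[
R(y):=\frac{U(y)}{V(y)}=\sum_{l=1}^nS\bigl(u(y-\lambda_l)\bigr).
\]
For $r\in\{-n,\dots,n\}$, let
\[
\Lambda_r(w)=\prod_{\substack{-n\le s\le n\\ s\ne r}}\frac{w-s}{r-s},
\qquad
A_r(x)=\prod_{\substack{-n\le s\le n\\ s\ne r}}\frac{U(x)-sV(x)}{r-s},
\]
so that $\Lambda_r(R(x))=A_r(x)/V(x)^{2n}$. Now apply Lemma~\ref{lem:sym} again, with an empty tuple $y$, with $h=V(x)^{2n}$, and with $g=A_r(x)$ and $g=xA_r(x)$ respectively. Both calls return the denominator $\prod_jV(\lambda_j)^{2n}$. If it is zero, we say that $u$ \emph{fails}. Otherwise we have computed, exactly, the Gaussian rationals
\begin{equation}\label{eq:musigma}
\mu_r=\sum_{j=1}^n\Lambda_r(R(\lambda_j)),\qquad
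\sigma_r=\sum_{j=1}^n\lambda_j\,\Lambda_r(R(\lambda_j)).
\end{equation}

\begin{lemma}\label{lem:extract}
A good direction $u$ does not fail. Moreover, $|\mu_r-m_r|\le1/4$ for every $r$, and $|\sigma_r/m_r-\lambda^{(r)}|\le2^{-T}$ whenever $m_r>0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:test}, each factor $P(u(\lambda_j-\lambda_l))+P(u(\lambda_l-\lambda_j))$ of $V(\lambda_j)$ is nonzero, so $u$ does not fail. The same lemma gives
\[
|R(\lambda_j)-r_j|\le n2^{-\tau}\le1 .
\]
On the disc $|w-r_j|\le1$, each of the $2n$ factors of $\Lambda_r$ has modulus at most $2n+1$, and its derivative has modulus at most $1$. Therefore, on this disc,
\[
|\Lambda_r'(w)|\le2n(2n+1)^{2n-1}\le(4^n)^{2n}=2^{4n^2}.
\]
It follows that $|\Lambda_r(R(\lambda_j))-\Lambda_r(r_j)|\le n2^{4n^2-\tau}$. The value $\Lambda_r(r_j)$ is $1$ if $r_j=r$ and is $0$ otherwise. Summing over $j$ gives
\[
|\mu_r-m_r|\le n^22^{4n^2-\tau}\le2^{5n^2-\tau}=2^{-b-T}\le1/4 .
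\]
If $m_r>0$, the same summation with the weights $\lambda_j$, of modulus at most $2^b$, gives $|\sigma_r-m_r\lambda^{(r)}|\le2^{-T}$. Dividing by $m_r\ge1$ finishes the proof.
\end{proof}

\subsection{Running all directions in parallel}\label{sec:all}

We cannot test directly whether a direction is good, so we test the answer that it produces. Say that a list $z_1,\dots,z_n\in\QQ(i)$ \emph{passes} if every coefficient of $\prod_j(x-z_j)-f(x)$ has modulus at most $2^{-E}$. This condition is decidable in $\TC$, by comparing squared moduli.

\begin{lemma}\label{lem:check}
\textup{(a)} If $|z_j-\lambda_j|\le2^{-T}$ for all $j$, then the list passes.
\textup{(b)} If a list passes, then after reordering $|z_j-\lambda_j|<2^{-t}$ for all $j$.
\end{lemma}

\begin{proof}
Write $\tilde f=\prod_j(x-z_j)$. For (a), use the identity
\[
\tilde f-f=\sum_{j=1}^n(\lambda_j-z_j)\prod_{l<j}(x-z_l)\prod_{l>j}(x-\lambda_l).
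\]
The sum of the moduli of the coefficients is submultiplicative, and for each linear factor it is at most $2+2^b\le2^{b+1}$. Hence every coefficient of $\tilde f-f$ has modulus at most
\begin{equation}\label{eq:product}
n\,2^{-T}2^{(b+1)(n-1)}\le2^{n(b+2)-T},
\end{equation}
and the right-hand side equals $2^{-E}$.

For (b), consider the discs of radius $2^{-t}$ around the distinct roots of $f$. They are disjoint, by~\eqref{eq:sep} and $t\ge B+2$. A point $x$ on the boundary of one of them is at distance at least $2^{-t}$ from every root, so $|f(x)|\ge2^{-tn}$. On the other hand, $|x|\le2^{b+1}$ and $\deg(\tilde f-f)<n$, so
\[
|\tilde f(x)-f(x)|\le n\,2^{-E}2^{(b+1)(n-1)}<2^{n(b+2)-E}=2^{-tn}.
\]
By Rouch\'e's theorem, $\tilde f$ and $f$ have the same number of roots, with multiplicity, in each open disc. This accounts for all $n$ roots of $\tilde f$.
\end{proof}

The complete algorithm is the following.
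\begin{enumerate}
\item Compute $f$, $b$, $B$ and the parameters~\eqref{eq:params}.
\item For all $k\in\{0,\dots,n^2\}$ in parallel, do the following with $u=1+ki$.
  \begin{enumerate}
  \item Compute $U$ and $V$.
  \item For all $r\in\{-n,\dots,n\}$ in parallel, compute $\mu_r$ and $\sigma_r$. Discard $k$ if $u$ fails.
  \item Let $\tilde m_r=\lfloor\re\mu_r+1/2\rfloor$. Discard $k$ unless the $\tilde m_r$ are nonnegative and have sum $n$.
  \item Form the list that contains $\tilde m_r$ copies of $\sigma_r/\tilde m_r$ for each $r$ with $\tilde m_r>0$. Discard $k$ unless this list passes.
  \end{enumerate}
\item Take the list of the least $k$ that was not discarded, divide its entries by $a$, and output it.
\end{enumerate}

Three observations establish that it has the required properties.
\begin{itemize}
\item \emph{Some $k$ survives.} By Lemma~\ref{lem:direction}, one of the directions is good. For this direction, Lemma~\ref{lem:extract} shows that $\tilde m_r=m_r$ for all $r$, and that the list approximates the multiset of roots to within $2^{-T}$. The list passes by Lemma~\ref{lem:check}(a).
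\item \emph{The output is correct.} This follows from Lemma~\ref{lem:check}(b), whether or not the selected direction is good.
\item \emph{The algorithm is in $\TC$.} It consists of a constant number of stages. Each stage applies a $\TC$ function from Section~\ref{sec:circuits} or Lemma~\ref{lem:sym} to polynomially many inputs. In particular, calls to Lemma~\ref{lem:sym} are nested only two deep. Each stage increases the length of the data at most polynomially, so all degrees and bit lengths remain polynomially bounded.
\end{itemize}
Theorem~\ref{thm:approx} follows. \qed

\subsection{Exact digits}\label{sec:exact}

To obtain exact digits and multiplicities we use the standard fact that a nonzero algebraic quantity cannot be very small. We state it in a form that is also used in Section~\ref{sec:related}.

\begin{lemma}\label{lem:sign}
Fix $c\ge1$. Given $F$ and $d,\ell\ge1$ in unary, one can compute in $\TC$ a unary number $t^*\ge\ell$ with the following property. Let $\beta_1,\dots,\beta_c$ be roots of $F$. Let $G$ be an integer polynomial in $2c$ variables, of total degree at most $d$, whose coefficients have absolute values summing to at most $2^\ell$. Then the sign of
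\[
\gamma=G(\re\beta_1,\im\beta_1,\dots,\re\beta_c,\im\beta_c)
\]
is computable in $\TC$ from $F$, $d$, $\ell$, $G$ and any $2^{-t^*}$-approximations of $\beta_1,\dots,\beta_c$ in $\QQ(i)$.
\end{lemma}

\begin{proof}
Put $\eta=\ell+d(b+1+\lceil\log_2a\rceil)$ and $\Delta=2(2n)^{2c}$, and let $t^*=(\Delta+2)\eta+d+1$.

For a root $\beta$ of $F$ and $\lambda=a\beta$, we have $2a\re\beta=\lambda+\bar\lambda$ and $2a\im\beta=-i(\lambda-\bar\lambda)$. These are algebraic integers whose conjugates have modulus at most $2^{b+1}$. Hence $(2a)^d\gamma$ is an algebraic integer whose conjugates have modulus at most $2^\ell(2^{b+1}a)^d\le2^\eta$. It lies in a field generated by $i$ and $2c$ roots of $f\bar f$, so its degree is at most $\Delta$. By~\eqref{eq:liouville}, either $\gamma=0$ or $|\gamma|\ge\theta$, where $\theta=2^{-(\Delta+1)\eta}$.

Let $\tilde\gamma$ be the value of $G$ at the approximations. All arguments, exact or approximate, have absolute value at most $2^{b+1}$. Therefore $|\tilde\gamma-\gamma|\le d\,2^\eta2^{-t^*}<\theta/2$. So $\gamma=0$ if $|\tilde\gamma|<\theta/2$, and otherwise $\gamma$ has the sign of $\tilde\gamma$.
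\end{proof}

\begin{theorem}\label{thm:exact}
$\RF$ is in $\TC$.
\end{theorem}

\begin{proof}
Take $t^*$ from Lemma~\ref{lem:sign} with $c=2$, $d=1$ and $\ell=t+b+2$, and run the algorithm of Theorem~\ref{thm:approx} once with precision $t^*$. Let $z_j$ approximate $\alpha'_j$. For all pairs $j,l$, Lemma~\ref{lem:sign} gives the signs of $\re\alpha'_j-\re\alpha'_l$ and $\im\alpha'_j-\im\alpha'_l$. We can thus group equal roots, count their multiplicities, and sort them.

Let $v$ be an integer nearest to $2^t\re z_j$. Then $|v|\le2^{t+b+1}$ and $|2^t\re\alpha'_j-v|<1$. So $\lfloor2^t\re\alpha'_j\rfloor$ equals $v$ if $2^t\re\alpha'_j-v\ge0$, and equals $v-1$ otherwise. Lemma~\ref{lem:sign} decides which case holds. Imaginary parts are treated in the same way.
\end{proof}

Theorems~\ref{thm:hard} and~\ref{thm:exact} together give the Main Theorem. The inclusions $\TC\subseteq\mathsf{NC}^1\subseteq\mathsf{L}$ give the following consequence.

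\begin{corollary}\label{cor:logspace}
$\RF$ is computable by uniform bounded fan-in circuits of polynomial size and logarithmic depth, and in deterministic logarithmic space.
\end{corollary}

\section{Related Results}\label{sec:related}

We begin with three classical problems on the location of roots. Part (a) below includes, for $G=x$ and $G=x^2+y^2-1$, the Routh--Hurwitz and Schur--Cohn problems and the corresponding spectral factorizations. Roots on the boundary are allowed.

\begin{theorem}\label{thm:location}
Given a nonconstant $F\in\QQ(i)[x]$, the following tasks are in $\TC$.
\begin{enumerate}
\item[\textup{(a)}] Given also $G\in\ZZ[x,y]$ and $t$ in unary, count the roots $\alpha$ for which $G(\re\alpha,\im\alpha)$ is positive, zero and negative, and approximate the coefficients of the three corresponding monic factors of $F$ to within $2^{-t}$.
\item[\textup{(b)}] Compute disjoint rational intervals that isolate the distinct real roots of $F$.
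\item[\textup{(c)}] List the roots of $F$ that lie in $\QQ(i)$, as not necessarily reduced fractions.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Approximate the roots with precision at least $\max\{t^*,t+n(b+2)\}$, classify them by Lemma~\ref{lem:sign}, and multiply out each class. The estimate that led to~\eqref{eq:product} bounds the error by $2^{-t}$.

(b) Lemma~\ref{lem:sign} identifies the real roots and the repetitions among them. By~\eqref{eq:sep}, distinct roots of $F$ are at distance at least $4\delta$, where $\delta=2^{-B}/(4a)$. For each distinct real root, take an approximation $z$ with error less than $\delta$ and output $[\re z-\delta,\re z+\delta]$.

(c) If a root $\alpha$ lies in $\QQ(i)$, then the algebraic integer $a\alpha$ lies in $\ZZ[i]$. Approximate the roots of $f$ to within $1/4$, round to the nearest Gaussian integers, keep those at which $f$ vanishes, and divide by $a$.
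\end{proof}

Next we consider the \emph{eigenvalue problem}: given a square integer matrix $A$ and $t$ in unary, produce the output of $\RF$ for $\det(xI-A)$. The matrix need not be diagonalizable or well conditioned.

\begin{theorem}\label{thm:eigen}
The eigenvalue problem and the integer determinant reduce to each other by $\TC$ reductions that make one round of parallel queries. For tridiagonal matrices, the eigenvalue problem is solvable in deterministic logarithmic space.
\end{theorem}

\begin{proof}
Let $A$ have order $n$. Query $\det(jI-A)$ for $j=0,\dots,n$, interpolate the characteristic polynomial, and apply Theorem~\ref{thm:exact}. Conversely, the eigenvalues are bounded in modulus by $n\max_{j,l}|A_{j,l}|$. So polynomially many digits determine their product to within $1/4$, and rounding gives $\det A$.

If $A$ is tridiagonal, the leading principal minors $\chi_l(x)$ of $xI-A$ satisfy
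\[
\chi_l=(x-A_{l,l})\chi_{l-1}-A_{l,l-1}A_{l-1,l}\,\chi_{l-2}.
\]
For each $x\in\{0,\dots,n\}$ and each prime of logarithmic length, this recurrence can be evaluated modulo the prime while storing only two residues and a counter. Chinese remaindering over polynomially many such primes gives the required determinants. The result follows because logarithmic-space functions are closed under composition.
\end{proof}

Finally, we scale the Main Theorem up to polynomials of exponential degree. A \emph{straight-line program} computes a polynomial in $\ZZ[x]$ from $1$ and $x$ by additions, subtractions and multiplications. For the following problem, Neff's algorithm gives a $\mathsf{PSPACE}$ bound.

\begin{theorem}\label{thm:ch}
Given a straight-line program for a nonconstant $F\in\ZZ[x]$, and integers $j$ and $t$ in binary, any specified bit of the $j$-th triple in the output of $\RF$ on $(F,t)$ can be computed in $\mathsf{CH}$.
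\end{theorem}

\begin{proof}
We use two facts from Allender, B\"urgisser, Kjeldgaard-Pedersen and Miltersen~\cite{ABKM09}. First, the sign and any specified bit of an integer given by a straight-line program can be computed in $\mathsf{CH}$. Second, if the bits of an exponentially long string are computable in $\mathsf{CH}$, then so are the bits of its image under a $\TC$ function, because each layer of the circuit costs one more $\mathsf{PP}$ oracle.

If the program has length $\ell$, then $\deg F\le2^\ell$, and the absolute values of the coefficients sum to at most $2^{2^\ell}$. By repeated squaring we obtain a program of length $O(\ell)$ for the integer $F(2^{2^{\ell+2}})$. The coefficient list of $F$ is a $\TC$ function of the binary expansion of this integer, as in Section~\ref{sec:circuits}. Compose this function with that of Theorem~\ref{thm:exact}, with $t$ written in unary, and apply the two facts.
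\end{proof}

The Main Theorem gives the factorization of a polynomial over $\CC$, and Theorem~\ref{thm:location} gives its linear factors over $\QQ$. Our method does not decide which sets of roots form the irreducible factors over $\QQ$, and we do not know whether that problem is in $\mathsf{NC}$.

\begin{thebibliography}{99}

\bibitem{Aar05} S.~Aaronson. Quantum computing, postselection, and probabilistic polynomial-time. \emph{Proceedings of the Royal Society A}, 461:3473--3482, 2005.

\bibitem{All04} E.~Allender. Arithmetic circuits and counting complexity classes. In \emph{Complexity of Computations and Proofs}, Quaderni di Matematica 13, 2004.

\bibitem{ABKM09} E.~Allender, P.~B\"urgisser, J.~Kjeldgaard-Pedersen, and P.~B. Miltersen. On the complexity of numerical analysis. \emph{SIAM Journal on Computing}, 38(5):1987--2006, 2009.

\bibitem{AGS26} R.~Andrews, A.~Garg, and \'E.~Schost. Hilbert's Nullstellensatz is in the counting hierarchy. arXiv:2602.17904, 2026.

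\bibitem{AW24} R.~Andrews and A.~Wigderson. Constant-depth arithmetic circuits for linear algebra problems. In \emph{FOCS}, 2024. arXiv:2404.10839.

\bibitem{BIS90} D.~A.~M. Barrington, N.~Immerman, and H.~Straubing. On uniformity within $\mathsf{NC}^1$. \emph{Journal of Computer and System Sciences}, 41(3):274--306, 1990.

\bibitem{BRS95} R.~Beigel, N.~Reingold, and D.~Spielman. PP is closed under intersection. \emph{Journal of Computer and System Sciences}, 50(2):191--202, 1995.

\bibitem{BFKT88} M.~Ben-Or, E.~Feig, D.~Kozen, and P.~Tiwari. A fast parallel algorithm for determining all roots of a polynomial with real roots. \emph{SIAM Journal on Computing}, 17(6):1081--1092, 1988.

\bibitem{BFSS06} A.~Bostan, P.~Flajolet, B.~Salvy, and \'E.~Schost. Fast computation of special resultants. \emph{Journal of Symbolic Computation}, 41(1):1--29, 2006.

\bibitem{Car96} J.-P. Cardinal. On two iterative methods for approximating the roots of a polynomial. In \emph{The Mathematics of Numerical Analysis}, Lectures in Applied Mathematics 32, AMS, 1996.

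\bibitem{GT19} A.~Gopal and L.~N. Trefethen. Solving Laplace problems with corner singularities via rational functions. \emph{SIAM Journal on Numerical Analysis}, 57(5):2074--2094, 2019.

\bibitem{HAB02} W.~Hesse, E.~Allender, and D.~A.~M. Barrington. Uniform constant-depth threshold circuits for division and iterated multiplication. \emph{Journal of Computer and System Sciences}, 65(4):695--716, 2002.

\bibitem{Jer12} E.~Je\v{r}\'abek. Root finding with threshold circuits. \emph{Theoretical Computer Science}, 462:59--69, 2012. arXiv:1112.3925.

\bibitem{LNY21} F.~Le~Gall, H.~Nishimura, and A.~Yakary{\i}lmaz. Quantum logarithmic space and post-selection. In \emph{TQC}, 2021.

\bibitem{Mei26} A.~Meiburg. $\exists\mathbb{R}\subseteq\mathsf{CH}$. arXiv:2610.10514, 2026.

\bibitem{MP75} D.~E. Muller and F.~P. Preparata. Bounds to complexities of networks for sorting and for switching. \emph{Journal of the ACM}, 22(2):195--201, 1975.

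\bibitem{Nef94} C.~A. Neff. Specified precision polynomial root isolation is in NC. \emph{Journal of Computer and System Sciences}, 48(3):429--463, 1994. Preliminary version in \emph{FOCS}, 1990.

\bibitem{NR96} C.~A. Neff and J.~H. Reif. An efficient algorithm for the complex roots problem. \emph{Journal of Complexity}, 12(2):81--115, 1996.

\bibitem{New64} D.~J. Newman. Rational approximation to $|x|$. \emph{Michigan Mathematical Journal}, 11(1):11--14, 1964.

\bibitem{OAI26} OpenAI. Existential--universal real sentences in the counting hierarchy. Preprint, \url{https://github.com/openai/math}, October 2026.

\bibitem{Pan96} V.~Y. Pan. Optimal and nearly optimal algorithms for approximating polynomial zeros. \emph{Computers \& Mathematics with Applications}, 31(12):97--138, 1996.

\bibitem{Rob80} J.~D. Roberts. Linear model reduction and solution of the algebraic Riccati equation by use of the sign function. \emph{International Journal of Control}, 32(4):677--687, 1980.

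\end{thebibliography}

\end{document}
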